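\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dist}{\operatorname{dist}}

\title{Dynamic Distance Oracles with Single-Exponential Stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fully dynamic distance oracle reports approximate distances in a graph that undergoes edge insertions and deletions. For update time $n^\rho$, the smallest stretch known so far is $(1/\rho)^{O(1/\rho)}$, due to Forster, Goranci, Nazari and Skarlatos [ESA'23].

We lower the stretch to $8^{4/\rho+1}$ and the query time from polynomial to constant. Like theirs, our oracle is randomized, has amortized update time and assumes an oblivious adversary. We also show that $2^{\Theta(1/\rho)}$ is the right bound for combinatorial algorithms: under the Boolean matrix multiplication conjecture, they need stretch at least $3^{1/(2\rho)-1}$. For arbitrary algorithms we prove a lower bound of $\Omega((1/\rho)^{\log_2 3})$ under the non-uniform OMv conjecture, which excludes the linear trade-off of static and decremental oracles.

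The oracle rests on an asymmetric hub labeling whose hubs keep their rank from one bootstrapping level to the next. The Thorup--Zwick hierarchy is then climbed only once over all levels together.
\end{abstract}

\section{Introduction}

Distance oracles are data structures for the approximate All-Pairs Shortest Paths (APSP) problem. In a static undirected graph, the oracle of Thorup and Zwick \cite{TZ05} has stretch $2k-1$ and takes about $n^{1/k}$ preprocessing time per edge. Essentially the same trade-off can be maintained under edge deletions \cite{Che18,LN22}. In both settings, a budget of $n^\rho$ time per edge therefore buys stretch $O(1/\rho)$.

Much less is known in the \emph{fully dynamic} setting, where edges are both inserted and deleted. Forster, Goranci, Nazari and Skarlatos \cite{FGNS23} were the first to combine constant stretch with an arbitrarily small polynomial update time. Their oracle has stretch $(256/\rho^2)^{4/\rho}$, amortized update time $\tilde O(n^\rho)$ and query time $\tilde O(n^{\rho/8})$. Haeupler, Long and Saranurak \cite{HLS24} later gave a deterministic oracle with worst-case update time and the larger stretch $2^{\mathrm{poly}(1/\rho)}$. They name the Thorup--Zwick trade-off as a main goal of this line of research. The known reductions \cite{ABKZ22,ABF23,JX23} do not give a lower bound beyond $\Omega(1/\rho)$, so the following question has been open by more than an exponential margin:
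\begin{center}
\emph{How small can the stretch of a fully dynamic oracle with update and query time $n^\rho$ be?}
\end{center}

\subsection{Our results}

Our main result replaces the base $256/\rho^2$ by an absolute constant and makes the query time independent of $n$.

\begin{corollary}\label{cor:main}
For every constant $0<\rho<1$, there is a randomized fully dynamic distance oracle for weighted undirected graphs with stretch $8^{4/\rho+1}$, amortized update time $O(n^\rho)$ and query time $2^{O(1/\rho)}$. Each answer is correct w.h.p.\ against an oblivious adversary.
\end{corollary}

This improves the stretch and the query time of \cite{FGNS23} for every $\rho$. It follows from the more general Theorem~\ref{thm:tradeoff}. The oracle is combinatorial, in the usual informal sense of avoiding algebraic tools such as fast matrix multiplication. Among such algorithms, it is conditionally optimal up to the constant in the exponent.

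\begin{theorem}\label{thm:bmm}
Let $L\ge1$ be an integer, and let $\alpha<3^L$ and $a,b\ge0$ be constants with $2La<1$ and $(2L-1)a+b<1$. Under the BMM conjecture, no combinatorial fully dynamic distance oracle has stretch $\alpha$, amortized update time $O(n^a)$ and query time $O(n^b)$. This holds even for unweighted graphs, a fixed query pair and an update sequence known in advance. In particular, update and query time $O(n^\rho)$ require stretch at least $3^{1/(2\rho)-1}$.
\end{theorem}

Our last result drops the restriction to combinatorial algorithms.

\begin{theorem}\label{thm:omv}
Let $L\ge1$ be an integer and $\alpha<3^L$ a constant. Under the non-uniform OMv conjecture, no fully dynamic distance oracle has stretch $\alpha$ with amortized update time and query time $O(n^{1/2^{L+1}})$. In particular, update and query time $O(n^\rho)$ require stretch $\Omega((1/\rho)^{\log_23})$.
\end{theorem}

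For example, $L=4$ rules out stretch $2k-1$ with time $O(n^{1/k})$ for $k=32$. We leave open whether the exponential lower bound holds for all algorithms. We also leave open whether stretch $2^{O(1/\rho)}$ is possible deterministically or with worst-case update time; in those settings we do not improve on \cite{HLS24}.

On the technical side, we keep the bootstrapping plan of \cite{FGNS23}. A decremental hub labeling handles the old edges, the recently inserted edges are attached to their hubs, and the resulting smaller instance is treated recursively. In \cite{FGNS23}, each of the $\Theta(1/\rho)$ levels loses a factor $\Theta(1/\rho^2)$. This loss has two causes, and we remove both.

First, hubs acquire hubs of their own, so label sizes and recourse multiply over the levels. We give each vertex a small set of \emph{pivots} and a large \emph{bunch}, and we pass only the pivots through the next labeling. Moreover, a label gains entries at only polylogarithmically many moments. As a result, we can afford bunches of size $n^{\Theta(\rho)}$ instead of $n^{\Theta(\rho^2)}$.

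Second, each level pays the full Thorup--Zwick stretch. However, a path is stretched a lot only if it is rerouted through a hub that lies much higher in the sampling hierarchy than all of its own vertices. We let vertices keep their rank in this hierarchy from level to level. The total loss is then a constant factor per level and a constant factor per rank.

\subsection{Related Work}

We group earlier work by its guarantees; \cite{FGNS23,HLS24} contain longer surveys.

\paragraph{Small stretch.}
Exact distances can be maintained in $\tilde O(n^2)$ amortized time per update \cite{DI04}, and $(2+\epsilon)$-approximate distances in $m^{1+o(1)}$ time \cite{Ber09}. Under the OMv conjecture, stretch $3-\epsilon$ is impossible with update time $O(n^{1/2-\delta})$ and query time $O(n^{1-\delta})$ \cite{HKNS15}. Both of our lower bounds nest the ``one edge versus three edges'' gadget behind this result.

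\paragraph{Larger stretch.}
Abraham, Chechik and Talwar \cite{ACT14} obtained constant stretch with sublinear update time. Forster, Goranci and Henzinger \cite{FGH21} obtained polylogarithmic stretch with small polynomial update time, and \cite{FGNS23} refines the reductions of these two papers. Deterministic oracles with superconstant stretch are due to Chuzhoy and Zhang \cite{CZ23} and to Kyng, Meierhans and Probst Gutenberg \cite{KMP24}. For insertions only, one can get stretch $(1/\rho)^{O(1/\rho)}$ in worst-case time $n^\rho$ \cite{CGHPS20}, and polylogarithmic stretch in polylogarithmic amortized time \cite{FNP23}.

\paragraph{Lower bounds for larger stretch.}
The bounds of \cite{ABKZ22,ABF23,JX23} for distance oracles were derived from the 3SUM or APSP hypotheses. Alman and Vassilevska Williams \cite{AW26} recently refuted both, and they list OMv among the conjectures that their algorithm does not affect. We know of no refutation of either conjecture used here.

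\section{Preliminaries}

The input is an undirected graph $G=(V,E)$ with $n$ vertices, at most $m\le n^2$ edges at any time, and positive integer weights bounded by a polynomial in $n$. It is initially empty. An oracle has \emph{stretch} $\alpha$ if it answers a query $(s,t)$ with a value between $\dist_G(s,t)$ and $\alpha\dist_G(s,t)$. It has \emph{amortized update time} $T$ if any $N$ updates take time at most $NT$. An \emph{oblivious adversary} fixes all operations in advance. ``W.h.p.'' means with probability at least $1-n^{-c}$ for any desired constant $c$. Our lower bounds only need each answer to be correct with probability $2/3$.

We work on a word RAM, and $\tilde O$ hides polylogarithmic factors. Tables indexed by vertices or pairs of vertices are lazily initialized arrays with constant access time. Our algorithm uses one external result.

\begin{theorem}[Bernstein, Probst Gutenberg and Saranurak \cite{BGS21}]\label{thm:sssp}
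Let $\epsilon>0$ be a constant. Given an undirected graph with $M$ edges and weights in $[1,W]$ that undergoes edge deletions, one can deterministically and explicitly maintain $(1+\epsilon)$-approximate distances from a fixed source to all vertices in total time $M^{1+o(1)}\operatorname{polylog}W$.
\end{theorem}

The \emph{BMM conjecture} (see \cite{AW14}) states that no combinatorial algorithm, randomized or not, multiplies two Boolean $\nu\times\nu$ matrices in time $O(\nu^{3-\epsilon})$ for a constant $\epsilon>0$. It is equivalent to the same statement for detecting a triangle in a graph with $\nu$ vertices \cite{VW18}.

In the OMv problem, a Boolean $\nu\times\nu$ matrix must be multiplied by $\nu$ vectors, and each product is due before the next vector arrives. The \emph{OMv conjecture} \cite{HKNS15} states that no algorithm with error probability $1/3$ does this in total time $O(\nu^{3-\epsilon})$. Its \emph{non-uniform} version is a stronger assumption. It also excludes algorithms that have random access to an advice string of polynomial length depending only on $\nu$.

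\section{Fully Dynamic Distance Oracle}

Section~\ref{sec:reduction} defines ranked hub labelings and turns a decremental algorithm for them into a fully dynamic oracle. Section~\ref{sec:decremental} constructs such an algorithm, and Section~\ref{sec:final} combines the two. Throughout, $k$ is an integer with $1\le k\le\log^{1/3}n$, so that $2^{O(k^2)}(\log n)^{O(k)}=n^{o(1)}$.

\subsection{Reduction from a decremental ranked hub-labeling scheme}\label{sec:reduction}

An \emph{entry} is a pair $(v,\delta)$ consisting of a vertex $v\in V$ and an integer \emph{length} $\delta\ge0$. When vertices have ranks, the rank of an entry is that of its vertex.

\begin{definition}[Ranked Hub Labeling]\label{def:labeling}
Let $F$ be a weighted multigraph whose vertex set contains $V$, and let $r\colon V\to\{0,\dots,k\}$ be a rank function. A \emph{ranked hub labeling} gives each $u\in V$ two sets of entries, its \emph{pivots} $P(u)$ and its \emph{bunch} $B(u)$, such that:
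\begin{enumerate}
\item Every entry $(v,\delta)$ of either set satisfies $\delta\ge\dist_F(u,v)$.
\item Both sets contain $(u,0)$. The other entries of $P(u)$ have distinct ranks, all larger than $r(u)$.
\item If $u,u'\in V$ are joined in $F$ by a walk of length $d$, and $i$ is the largest rank of a vertex of $V$ on the walk, then there are $(v,\delta)\in P(u)$ and $(v,\delta')\in B(u')$ with
\[
r(v)\ge i\qquad\text{and}\qquad \delta+\delta'\le4\cdot2^{r(v)-i}\,d .
\]
\end{enumerate}
\end{definition}

We use one rank function per level. Let $p$ be the largest power of two that is at most $n^{-1/k}/4$. For $v\in V$ and $1\le j\le k$, let $g_j(v)$ be independent geometric variables with $\Pr[g_j(v)\ge t]=p^t$ for $t=0,1,\dots$. They are drawn once, when first needed. Set
\[
r_0(v)=0,\qquad r_j(v)=\min\{k,\;r_{j-1}(v)+g_j(v)\}.
\]

\begin{definition}[Decremental Scheme]\label{def:scheme}
A \emph{decremental ranked hub-labeling scheme} with parameters $\gamma,\zeta,\kappa\ge1$ receives an index $1\le j\le k$ and a multigraph $F$ with $M\le n^{O(1)}$ edges and positive integer weights at most $W\le n^{O(k)}$.\footnote{Vertices $u$ that are initially isolated are not stored. They have $P(u)=B(u)=\{(u,0)\}$.} While edges of $F$ are deleted, it maintains sets $P(u)$ and $B(u)$ with lengths $O(MW)$ and reports all their changes. It has the following guarantees.
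\begin{itemize}
\item Every bunch has size at most $\gamma$, and the total time is at most $\kappa M$.
\item Every vertex $u$ is \emph{reset} at most $\zeta$ times. At a reset, both of its sets may change arbitrarily. Between resets, $P(u)$ is fixed and $B(u)$ only loses entries.
\item For the ranks $r_j$, Properties 1 and 2 always hold. W.h.p.\ Property 3 holds at all times, provided that $g_j$ and the scheme's own random bits are independent of $F$, its deletions and $g_1,\dots,g_{j-1}$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:reduction}
A decremental ranked hub-labeling scheme with parameters $\gamma,\zeta,\kappa\le n^{O(1)}$ yields a fully dynamic distance oracle with amortized update time $m^{1/k}\gamma\kappa\zeta^k n^{o(1)}$ and query time $2^{O(k)}$. The oracle never underestimates a distance, and each answer has stretch at most $8^k$ w.h.p.
\end{lemma}

\begin{proof}
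We describe the oracle, then bound its stretch, and then bound its running time.

\paragraph{Reduction.}
A \emph{star} $x$ consists of two lists of entries, $P(x)$ and $B(x)$, in which repetitions are allowed. The oracle has levels $j=1,\dots,k$. The input of level $j$ is a set $X_j$ of stars that undergoes three kinds of operations: a star is inserted, a star is deleted, or an entry is removed from the list $B(x)$ of a star $x$.

By scaling, we assume that all weights of $G$ are even. The set $X_1$ has one star $x$ for each current edge $uv$ of $G$, with $P(x)=B(x)=\{(u,w/2),(v,w/2)\}$, where $w$ is the weight of $uv$.

Let $\ell=\lceil m^{1/k}\rceil$. Level $j$ works in phases, and a phase ends with its $\ell^{k-j}$-th insertion. The stars present at the start of the phase are \emph{old}, and those inserted later are \emph{new}. The graph $F_j$ consists of $V$ and one further vertex for each old star $x$. For each entry $(v,w)$ of $P(x)$ or $B(x)$, it has an edge $xv$ of weight $w$. During a phase, $F_j$ only loses edges. In every phase we run a fresh copy of the scheme on $F_j$ with the ranks $r_j$, and we denote its sets by $P_j(u)$ and $B_j(u)$.

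The \emph{image} of a star $x$ at level $j$ is the star $x'$ with
\begin{align*}
P(x')&=\{(v,w+\delta):(u,w)\in P(x),\ (v,\delta)\in P_j(u)\},\\
B(x')&=\{(v,w+\delta):(u,w)\in P(x),\ (v,\delta)\in B_j(u)\}\cup B(x).
\end{align*}
Both lines expand only the list $P(x)$. Since $(u,0)\in P_j(u)$, we have $P(x)\subseteq P(x')$ and $B(x)\subseteq B(x')$.

The set $X_{j+1}$ consists of the current images of the new stars of level $j$. We maintain it as follows.
\begin{itemize}
\item When a new star is inserted or deleted, so is its image. When a phase ends, all images are deleted. The insertion that ends the phase creates no image.
\item When a vertex occurring in $P(x)$ is reset, the image of the new star $x$ is deleted, and then its recomputed image is inserted.
\item Every other change removes an entry from some $B(x)$ or $B_j(u)$. We remove the corresponding entries from the images.
\end{itemize}
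Each update of $G$ is processed level by level. At level $k$ every insertion ends a phase, so $X_{k+1}$ is always empty.

For a query $(s,t)$, let $x^s_1$ be the star whose two lists are $\{(s,0)\}$, and let $x^s_{j+1}$ be the image of $x^s_j$ at level $j$. Define $x^t_j$ in the same way. These \emph{query stars} are not inserted anywhere. We return
\begin{equation}\label{eq:query}
\min\{w+w':(v,w)\in P(x^s_{k+1}),\ (v,w')\in B(x^t_{k+1})\},
\end{equation}
where the minimum of the empty set is $\infty$.

\paragraph{Correctness.}
Every star descends from a current edge of $G$, from $s$, or from $t$. Its \emph{origin} is the midpoint of that edge, or that vertex. We claim that every entry $(v,w)$ of a star has $w$ at least the distance in $G$ from the origin to $v$. This is clear at level 1. If it holds at level $j$, then $\dist_{F_j}(u,v)\ge\dist_G(u,v)$ for all $u,v\in V$. Property 1 and the triangle inequality then give the claim at level $j+1$. Hence \eqref{eq:query} is at least $\dist_G(s,t)$.

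The operations on $X_j$ are determined by the updates of $G$ and by the random choices of levels $1,\dots,j-1$. The independence condition of Definition~\ref{def:scheme} is therefore met. So at a given query, w.h.p.\ all $k$ current labelings have Property 3. We assume this, and we assume that $s$ and $t$ are connected.

A \emph{link} from a star $x$ to a star $y$ is a pair of entries $(v,w)\in P(x)$ and $(v,w')\in B(y)$. Its vertex is $v$, its length is $w+w'$, and its \emph{cost} at level $j$ is $(w+w')2^{-r_{j-1}(v)}$. Let $c_j(x,y)$ be the smallest number such that there are links of at most this cost both from $x$ to $y$ and from $y$ to $x$. A \emph{chain} at level $j$ is a sequence of stars that starts with $x^s_j$, ends with $x^t_j$, and has all its other members in $X_j$. Its cost is the sum of $c_j$ over consecutive members.

A shortest path from $s$ to $t$ gives a chain of cost $\dist_G(s,t)$ at level 1. We show that a chain of cost $C$ at level $j$ gives a chain of cost at most $4C$ at level $j+1$. Regard the query stars as new, drop all old stars from the chain, and replace the remaining stars by their images. Let $x$ and $y$ be consecutive remaining stars, and let $C_{xy}$ be the cost of the part of the original chain between them. It suffices to show that
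\begin{equation}\label{eq:segment}
c_{j+1}(x',y')\le4C_{xy}.
\end{equation}

If no old star lies between $x$ and $y$, then every link between them is also a link between their images. Its cost does not grow, because $r_j\ge r_{j-1}$.

Otherwise, let $z_1,\dots,z_h$ be the old stars between them. Choose cheapest links from $x$ to $z_1$, from each $z_a$ to $z_{a+1}$, and \emph{from $y$ to $z_h$}. The first link uses an entry $(u,w)\in P(x)$, and the last uses an entry $(u',w')\in P(y)$. All other entries of these links belong to old stars, so they form a walk from $u$ to $u'$ in $F_j$. Let $d$ be the length of this walk, and let $i$ be the largest value of $r_j$ on its vertices in $V$. These are exactly the vertices of the chosen links, and the links have total length $w+d+w'$. As $r_{j-1}\le r_j$, we get
\[
C_{xy}\ge(w+d+w')\,2^{-i}.
\]
Let $(v,\delta)\in P_j(u)$ and $(v,\delta')\in B_j(u')$ be given by Property 3. Then $(v,w+\delta)\in P(x')$ and $(v,w'+\delta')\in B(y')$ form a link from $x'$ to $y'$. Its cost is
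\[
(w+w'+\delta+\delta')\,2^{-r_j(v)}\le(w+w'+4d)\,2^{-i}\le4C_{xy}.
\]
The reversed walk gives a link from $y'$ to $x'$ with the same bound. This proves \eqref{eq:segment}.

We thus reach a chain of cost at most $4^k\dist_G(s,t)$ at level $k+1$. Since $X_{k+1}$ is empty, this chain consists of the two query stars. All ranks are at most $k$, so there is a link from $x^s_{k+1}$ to $x^t_{k+1}$ of length at most $2^k4^k\dist_G(s,t)$. This bounds \eqref{eq:query} as claimed.

\paragraph{Update and query time.}
For a star $x$ at level $j$, let $\mu(x)=\sum_{(u,w)\in P(x)}2^{-r_{j-1}(u)}$. By Property 2,
\[
\sum_{(v,\delta)\in P_j(u)}2^{-r_j(v)}\le2\cdot2^{-r_j(u)}\le2\cdot2^{-r_{j-1}(u)},
\]
so $\mu(x')\le2\mu(x)$. At level 1, stored stars have $\mu=2$ and query stars have $\mu=1$. Hence every star that occurs has $\mu(x)\le2^k$, and so
\[
|P(x)|\le4^k\qquad\text{and}\qquad|B(x)|\le2+k4^k\gamma .
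\]
Also $|X_j|\le\ell^{k-j+1}$ at all times. In particular, each $F_j$ has $n^{O(1)}$ edges, and the lengths grow by a factor $n^{O(1)}$ per level. They stay below $n^{O(k)}$ and fit into $O(k)$ words.

Let $N_j$ be the total number of insertions into $X_j$. A star is new in at most one phase, and in that phase each vertex of $P(x)$ is reset at most $\zeta$ times. Therefore
\[
N_{j+1}\le(1+4^k\zeta)N_j,\qquad\text{and so}\qquad N_j\le\zeta^kn^{o(1)}N_1 .
\]
With pointers from each vertex and entry to the images that depend on it, creating an image and eventually removing all its entries takes time $\gamma n^{o(1)}$. In the first phase of level $j$, the graph $F_j$ has no edges. Every later phase takes time $\ell^{k-j+1}\gamma\kappa n^{o(1)}$, which we charge to the $\ell^{k-j}$ insertions of the preceding phase. The total time is thus $\sum_jN_j\ell\gamma\kappa n^{o(1)}$. Since $N_1$ is at most the number of updates, the bound on the update time follows.

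For a query, we compute the lists $P(x^s_j)$ and $P(x^t_j)$ for all $j$, but not the lists $B(\cdot)$. The value \eqref{eq:query} equals the minimum of $w+w'+\delta$ over all $j\le k$, $(v,w)\in P(x^s_{k+1})$, $(u,w')\in P(x^t_j)$ and $(v,\delta)\in B_j(u)$. During updates we keep the smallest such $\delta$ for each $j,u,v$ in a table. A query then needs at most $k16^k$ lookups, and takes time $2^{O(k)}$.
\end{proof}

\subsection{Decremental ranked hub-labeling scheme}\label{sec:decremental}

Our labels are approximate Thorup--Zwick pivots and bunches \cite{TZ05}. They are compared in one direction only, as in the routing scheme of \cite{TZ01}. Since the ranks are partly inherited from earlier levels, we do not use an existing decremental oracle. Instead we maintain distances to random sets of sources, in the manner of \cite{Mat96}, and recover the names of nearby sources bit by bit. Random tie-breaking keeps the pivots stable, as in \cite{BKS12}.

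\begin{lemma}\label{lem:scheme}
There is a decremental ranked hub-labeling scheme with $\gamma=\tilde O(n^{1/k})$, $\zeta=\tilde O(1)$ and $\kappa=n^{1/k+o(1)}$.
\end{lemma}

\begin{proof}
Write $r=r_j$ and $\dist=\dist_F$. Let $A_i=\{v\in V:r(v)\ge i\}$, so that $A_{k+1}=\emptyset$. The distance to the empty set is $\infty$. Let $\beta=1.01$ and $b=\lceil Cp^{-1}\log n\rceil$, where $C$ is a large constant.

\paragraph{Distances to sets.}
For a fixed set $Z\subseteq V$, we can maintain non-decreasing estimates with
\[
\dist(u,Z)\le\tilde d(u,Z)\le\beta\dist(u,Z)
\]
in total time $Mn^{o(1)}$. Their finite values lie in a fixed set $\Lambda$ of $\tilde O(1)$ integers. To do so, join a new source to $Z$ by unit edges and apply Theorem~\ref{thm:sssp} with $\epsilon=1/400$, subdividing parallel edges if necessary. Subtract 1 from each estimate and round down to an integer. Then round up to the next value that is $0$ or of the form $\lfloor(1+\epsilon)^a\rfloor$ with $a\in\mathbb N$, and keep the largest value seen so far.

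\paragraph{Construction.}
For each rank $i$, draw $\lceil Cb\log n\rceil$ \emph{samples}. A sample contains each vertex of rank $i$ independently with probability $1/b$. Identify $V$ with a set of bit strings of length $\lceil\log_2 n\rceil$. For a sample $Z$, let $Z_{l,c}$ be the set of its members whose $l$-th bit is $c$. We maintain estimates for all the sets $A_i$, $Z$ and $Z_{l,c}$, of which there are $\tilde O(n^{1/k})$.

A sample $Z$ \emph{certifies} $v$ for $u$ if
\[
\tilde d(u,Z_{l,1-v_l})>\beta\,\tilde d(u,Z)\qquad\text{for every bit position }l .
\]
A member $z$ of $Z$ nearest to $u$ satisfies $\tilde d(u,Z_{l,z_l})\le\beta\tilde d(u,Z)$ for all $l$. So a certified $v$ must equal $z$, and then $\dist(u,v)\le\tilde d(u,Z)$. Conversely, $Z$ certifies $v\in Z$ if $\dist(u,v)$ is finite and all other members of $Z$ are at distance more than $\beta^2\dist(u,v)$ from $u$.

An entry $(v,\delta)$ with $\delta\in\Lambda$ is \emph{valid} for $u$ if some sample $Z$ certifies $v$ for $u$ and has $\tilde d(u,Z)\le\delta$. An \emph{epoch} of $u$ is a maximal time interval in which none of the estimates $\tilde d(u,A_i)$ changes. Each vertex has $\tilde O(1)$ epochs. The labels are defined as follows.
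\begin{itemize}
\item $B(u)$ consists of $(u,0)$ and all entries that have been valid at every time since the current epoch of $u$ began.
\item $P(u)$ consists of $(u,0)$ and, for each $i>r(u)$, a shortest entry of rank $i$ in $B(u)$, if there is one. Ties are broken by a uniformly random order of the vertices.
\end{itemize}
We reset $u$ whenever an epoch of $u$ begins or $P(u)$ changes. Properties 1 and 2 are immediate.

\paragraph{Size, resets and time.}
A sample certifies at most one vertex for $u$, so $|B(u)|=\tilde O(n^{1/k})$. Each estimate changes $\tilde O(1)$ times. A change that concerns a sample is processed in $\tilde O(1)$ time, and a new epoch is started in $\tilde O(n^{1/k})$ time. Hence $\kappa=n^{1/k+o(1)}$.

Fix a vertex $u$, one of its epochs, a rank $i$ and a length $\delta\in\Lambda$. The entries of $B(u)$ with this rank and length disappear in an order that is independent of the tie-breaking order. List them from the last to disappear to the first. An entry can become a pivot only if it is a prefix minimum of this list in the tie-breaking order. The number of prefix minima is a sum of at most $n$ independent indicators with means $1,\frac12,\frac13,\dots$, so it is $O(\log n)$ w.h.p. Thus, for a suitable $\zeta=\tilde O(1)$, w.h.p.\ every vertex has fewer than $\zeta$ resets.

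If a vertex $u$ does reach its $\zeta$-th reset, we fix $P(u)=B(u)=\{(u,0)\}$ from then on. The bound on the resets then holds with certainty. Below we assume that this does not happen.

\paragraph{The bunches contain all nearby vertices.}
Let
\[
Y_i(u)=\{v\in V:r(v)=i,\ \dist(u,v)<\dist(u,A_{i+1})\}.
\]
For $i<k$, condition on $F$, its deletions, $r_{j-1}$ and the set $A_i$. Since $g_j$ is memoryless, the members of $A_i$ belong to $A_{i+1}$ independently, each with probability at least $p$. Scanning them by distance from $u$ shows that $\Pr[|Y_i(u)|\ge b]\le(1-p)^b$ at any fixed time.

For $i=k$, a union bound over the ways of writing $k$ as an ordered sum of $j$ non-negative integers gives
\[
\Pr[r(v)=k]\le\binom{k+j-1}{j-1}p^k\le(4p)^k\le\frac1n .
\]
So $|A_k|\le b$ w.h.p.\ by a Chernoff bound.

There are at most $M+1$ versions of $F$, so w.h.p.\ $|Y_i(u)|\le b$ for all $i$ and $u$ at all times. Given $v\in Y_i(u)$, a sample $Z$ of rank $i$ then satisfies $Z\cap Y_i(u)=\{v\}$ with probability at least $1/(eb)$. Hence w.h.p.\ such a sample exists for all $i,u,v$ at all times. We claim that, on this event,
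\begin{equation}\label{eq:complete}
\beta^3\dist(u,v)<\dist(u,A_{r(v)+1})\quad\Longrightarrow\quad(v,\delta)\in B(u)\text{ for some }\delta\le\beta\dist(u,v).
\end{equation}
To see this, let $i=r(v)$, and let $\dist'$ denote the distances at any time from the start of the current epoch of $u$ until now. The estimate for $A_{i+1}$ has not changed since that time, and distances only grow. So
\[
\dist'(u,A_{i+1})\ge\dist(u,A_{i+1})/\beta>\beta^2\dist(u,v)\ge\beta^2\dist'(u,v).
\]
At that time $v$ was therefore in $Y_i(u)$, and some sample $Z$ of rank $i$ met $Y_i(u)$ in $v$ alone. The other members of $Z$ were at distance at least $\dist'(u,A_{i+1})$ from $u$. Hence $Z$ certified $v$, with $\tilde d(u,Z)\le\beta\dist(u,v)$. If $\delta$ is the largest element of $\Lambda$ that is at most $\beta\dist(u,v)$, then $(v,\delta)$ has been valid throughout the epoch. This proves \eqref{eq:complete}.

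\paragraph{Stretch.}
Let $a_0=1$ and $a_t=1.6\cdot2^t$ for $t\ge1$. Since $\beta^4<1.05$, for all $t\ge0$ we have
\begin{equation}\label{eq:constants}
\beta^4(a_t+1)\le a_{t+1}-1\qquad\text{and}\qquad\beta^2(2a_t+1)\le4\cdot2^t .
\end{equation}
Let $u,u',d,i$ be as in Property 3, so that $\dist(u,A_i)\le d$ and $i\ge r(u)$. Let $t\ge0$ be minimal with $\dist(u,A_{i+t+1})>a_{t+1}d$, and put $h=i+t$. Then $h\le k$ and $\dist(u,A_h)\le a_td$.

A vertex of $A_h$ nearest to $u$ has rank exactly $h$ and satisfies the premise of \eqref{eq:complete}. Hence $P(u)$ contains an entry $(v,\delta)$ of rank $h$ with $\delta\le\beta a_td$. (If $h=r(u)$, take $(u,0)$.) It follows that $\dist(u',v)\le\beta(a_t+1)d$, and by \eqref{eq:constants},
\[
\dist(u',A_{h+1})>(a_{t+1}-1)d\ge\beta^3\dist(u',v).
\]
By \eqref{eq:complete}, the bunch $B(u')$ contains an entry $(v,\delta')$ with $\delta'\le\beta^2(a_t+1)d$. So $\delta+\delta'\le\beta^2(2a_t+1)d\le4\cdot2^td$, which is Property 3.
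\end{proof}

\subsection{The resulting oracle}\label{sec:final}

\begin{theorem}\label{thm:tradeoff}
For every integer $1\le k\le\log^{1/3}n$, there is a fully dynamic distance oracle with amortized update time $m^{1/k}n^{2/k+o(1)}$ and query time $2^{O(k)}$. It never underestimates a distance, and against an oblivious adversary each answer has stretch at most $8^k$ w.h.p.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:reduction} to the scheme of Lemma~\ref{lem:scheme}, and note that $\zeta^k=n^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $k=\lfloor4/\rho\rfloor+1$. Since $m\le n^2$ and $4/k<\rho$, the update time is $n^{4/k+o(1)}=O(n^\rho)$.
\end{proof}

\section{Lower Bounds}

Both lower bounds start from the observation used in \cite{HKNS15}: a path between the two sides of a bipartite graph has either one edge or at least three. We amplify this gap by replacing every edge with another bipartite gadget.

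\subsection{Reduction from triangle detection}

\begin{proof}[Proof of Theorem~\ref{thm:bmm}]
We use the oracle to detect a triangle in a graph $H$ with $\nu$ vertices in time $O(\nu^{3-\epsilon})$. Choose a constant $\eta$ with $a<\eta<1/(2L)$ and $b<1-(2L-1)\eta$. Choose integers $q\ge1/\eta$ and $\lambda\ge2$ with $\alpha(\lambda+2L)<3^L\lambda$.

\paragraph{Reduction.}
After padding, the vertex set of $H$ is $[D]^q$ and $\nu=D^q$. A string $x=(x_0,\dots,x_{3q-1})\in[D]^{3q}$ encodes three vertices of $H$, one for each residue class of positions modulo 3. Let $e_i(x)$ be the statement that the two vertices not involving position $i$ are adjacent. Then $e_i(x)$ does not depend on $x_i$, and $x$ is a triangle if and only if $e_i(x)$, $e_{i+1}(x)$ and $e_{i+2}(x)$ all hold. We write $x[i\leftarrow f]$ for $x$ with digit $i$ replaced by $f$.

For $i=2L,2L-2,\dots,0$, we define a graph $\Gamma_i(x)$ with a source and a sink. The graph $\Gamma_{2L}(x)$ is a path of $\lambda$ edges from the source to the sink, whose first edge is present only if $e_{2L}(x)$ holds. For $i<2L$, the graph $\Gamma_i(x)$ has further vertices $y_1,\dots,y_D$ and $z_1,\dots,z_D$, and it contains:
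\begin{itemize}
\item for all $f,g\in[D]$, a copy of $\Gamma_{i+2}(x[i\leftarrow f,\,i+1\leftarrow g])$ with source $y_g$ and sink $z_f$;
\item an edge from the source to $y_{x_{i+1}}$, if $e_i(x)$ holds;
\item an edge from $z_f$ to the sink, for each $f$ such that $e_{i+1}(x[i\leftarrow f])$ holds.
\end{itemize}
The graph $\Gamma_0(x)$ has $\Theta(D^{2L})$ vertices and does not depend on $x_0$.

A \emph{sweep} fixes the digits above position $2L$. It then runs through all $D^{2L}$ values of $(x_1,\dots,x_{2L})$ like a counter, with $x_1$ changing fastest, and maintains $\Gamma_0(x)$. There are $D^{3q-2L-1}$ sweeps. We execute them $R=\lceil D^{1/\eta-2L}\rceil$ at a time, on graphs that share their source $s$ and their sink $t$ and are otherwise disjoint. After each counter step we query $(s,t)$. We report a triangle if some answer is below $3^L\lambda$.

The operations do not depend on the answers. Taking the median over $O(\log\nu)$ copies of the oracle, we may therefore assume that all answers are correct.

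\paragraph{Correctness.}
Suppose that $x$ is a triangle. Then $\Gamma_i(x)$ contains a path from its source through $y_{x_{i+1}}$, a copy of $\Gamma_{i+2}(x)$ and $z_{x_i}$ to its sink. By induction, the distance in $\Gamma_0(x)$ is at most $\lambda+2L$. Hence some answer is below $3^L\lambda$.

Suppose that $H$ has no triangle. For $i<2L$, a simple path from the source to the sink of $\Gamma_i(x)$ crosses an odd number of the copies of $\Gamma_{i+2}$. Assume that it crosses only one. This copy is $\Gamma_{i+2}(x')$ for some $x'=x[i\leftarrow f]$. The first edge of the path gives $e_i(x')$, the last edge gives $e_{i+1}(x')$, and the first edge inside the copy gives $e_{i+2}(x')$. So $x'$ is a triangle, a contradiction. The path therefore crosses at least three copies. By induction, every queried distance is at least $3^L\lambda$.

\paragraph{Running time.}
The graph $\Gamma_0(x)$ contains $D^i$ copies of $\Gamma_i$. In each of them, the digits below position $i$ are determined by the place of the copy, and digit $i$ is irrelevant. The edge at the source of the copy thus depends only on the digits $x_{i+1},x_{i+2},\dots$, which take $D^{2L-i}$ successive values in a sweep. For $i<2L$, the $D$ possible edges at its sink depend only on $x_{i+2},x_{i+3},\dots$, which take $D^{2L-i-1}$ successive values. So a sweep needs $O(D^{2L})$ updates and adjacency lookups, including those that build and remove the graph.

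In total there are $O(\nu^3/D)$ updates and $O(\nu^3/(RD))$ queries, on a graph with $n=\Theta(RD^{2L})=\Theta(D^{1/\eta})$ vertices. They take time
\[
\tilde O\left(\nu^3\left(\frac{n^a}{D}+\frac{n^b}{RD}\right)\right)
=\tilde O\left(\nu^3\left(n^{a-\eta}+n^{b-1+(2L-1)\eta}\right)\right).
\]
Both exponents of $n$ are negative, so this is $O(\nu^{3-\epsilon})$ for some $\epsilon>0$. Outside the oracle, the algorithm only uses counters, comparisons and adjacency lookups, so it is combinatorial if the oracle is.

For the last statement of the theorem, take $a=b=\rho$ and $L=\lceil1/(2\rho)\rceil-1$; the statement is trivial if $L=0$.
\end{proof}

\subsection{Reduction from online matrix-vector multiplication}

In the OuMv problem, we are given a Boolean $\nu\times\nu$ matrix $A$. In each of $\nu$ rounds, we receive vectors $u,v$ and must output the Boolean product $u^{\mathsf T}Av$. An $O(\nu^{3-\epsilon})$-time algorithm for OuMv yields one for OMv, with a smaller $\epsilon$ \cite[Section 2]{HKNS15}. That reduction is black-box, so it also applies to algorithms with advice.

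We show that an oracle either solves OuMv quickly, or can be turned into an algorithm for smaller graphs with a third of the gap. The proof uses the minimax theorem as in the hard-core lemma \cite{Imp95}, together with sampled strategies as in \cite{LY94}.

\begin{proof}[Proof of Theorem~\ref{thm:omv}]
Suppose that such an oracle exists, and let $\nu$ be large. Set
\[
\theta=2^{-(L+2)},\quad K=\lceil\nu^\theta\rceil,\quad\tau=K^{-\theta/(3L+1)},\quad S_0=K,\quad S_j=KS_{j-1}^2\lceil\log\nu\rceil^2 .
\]
Then $S_L=\tilde O(K^{2^{L+1}-1})\le\sqrt\nu$.

\paragraph{Testers.}
A \emph{script of size $S$} is a sequence of at most $S$ operations on an initially empty graph with at most $S$ vertices. An operation inserts an edge of length 0 or 1, deletes an edge, or queries the distance between two fixed vertices.

A \emph{$j$-tester} is a randomized program that processes any script of size $S_j$ online, in total time $K\tau^{3j+1}S_j$. At each query, with probability at least $2/3$, it says \emph{near} if the distance is at most 1 and \emph{far} if the distance is at least $3^j$. Its description, including advice, has at most $\nu^{c_j}$ bits. Here $c_L=1$, and each constant $c_{j-1}$ is sufficiently large in terms of $c_j$.

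The oracle gives an $L$-tester: replace the lengths 0 and 1 by the weights $1$ and $S_L^2$, and say near if the estimate is below $3^LS_L^2$. This is correct because $\alpha(S_L^2+S_L)<3^LS_L^2$. The time per operation is $\tilde O(K^{1-2\theta})\le K^{1-\theta}=K\tau^{3L+1}$.

No $0$-tester exists, since distance 1 would require both answers. So there is a $j\ge1$ for which a $j$-tester exists but no $(j-1)$-tester does. Let $\mathcal T$ be the majority vote of $O(\log\nu)$ copies of this $j$-tester, so that $\mathcal T$ has error probability at most $\nu^{-5}$. Write $S=S_{j-1}$.

\paragraph{A list of hard scripts.}
Reserve vertex names $z_g,z'_g$ for $g\in[S]$. Let $\pi$ be a permutation of $[S]$. The \emph{$\pi$-translation} of a script of size $S$ represents the $i$-th inserted unit edge $xy$ by the two edges $xz_{\pi(i)}$ and $z'_{\pi(i)}y$ of length 0. It leaves the other edges and the queries unchanged.

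A \emph{snapshot} consists of a permutation $\pi$ and a state of $\mathcal T$, including its random bits. It acts as a deterministic program on scripts of size $S$. It feeds the $\pi$-translation to $\mathcal T$, started in that state, and copies the answers. Once $\mathcal T$ has made $t=K\tau^{3j}S$ steps, the snapshot stops it and says far to all remaining queries. Snapshots and scripts both have descriptions of polynomial length.

A distribution on snapshots is \emph{sound} if, for every script of size $S$ and every query in it with distance at least $3^{j-1}$, it says near with probability at most $\nu^{-5}$. A \emph{challenge} is a script of size $S$ that ends in a query with distance at most 1. A snapshot \emph{passes} the challenge if its last answer is near. We claim:
\begin{quote}
$(*)$ There is a list of $\nu^{O(1)}$ challenges such that every sound distribution passes a uniformly random challenge from the list with probability at most $2\tau$.
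\end{quote}

The sound distributions form a convex polytope. By the minimax theorem, one of the following two cases holds.

In the first case, some distribution on challenges is passed by every sound distribution with probability at most $\tau$. Draw polynomially many challenges from it. By Hoeffding's inequality and a union bound over all snapshots, some outcome preserves the passing probability of every snapshot up to $\tau$. This gives $(*)$.

In the second case, some sound distribution passes every challenge with probability at least $\tau$. By the same sampling argument, a list of polynomially many snapshots preserves the probabilities of all its answers on all scripts up to $\nu^{-5}$. Use this list as advice. Run $\lceil4/\tau\rceil$ random members of it side by side, storing their memory writes separately, and say near if one of them does. The error probability is at most $(1-\tau/2)^{4/\tau}<1/3$ at distance at most 1. It is at most $2\nu^{-5}\lceil4/\tau\rceil<1/3$ at distance at least $3^{j-1}$. The time is $\tilde O(t/\tau)\le K\tau^{3(j-1)+1}S$. This is a $(j-1)$-tester, contrary to the choice of $j$. Hence $(*)$ holds.

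\paragraph{Reduction.}
The advice of our OuMv algorithm consists of $j$, $\mathcal T$ and the list from $(*)$. At the end of each challenge, some path of length at most 1 joins the query pair. With the challenge we store the insertion number of the unit edge on this path, or the number 1 if the path has no unit edge.

Let $D=\lceil\sqrt{KS}\rceil\le S$. Cut $A$ into $D\times D$ blocks and group them into \emph{batches} of $S$ blocks, padding with zeros. Group the rounds into \emph{periods} of $K$ rounds. A block is \emph{positive} in a round if it has a 1 in a row selected by $u$ and a column selected by $v$.

For each batch and period, we run a fresh copy of $\mathcal T$. First we insert each block $g\in[S]$ of the batch as a bipartite graph with unit edges, on its own vertices. In each round, we join $z_g$ to the selected rows and $z'_g$ to the selected columns of block $g$ by edges of length 0, replacing those of the previous round. Within this gadget, the distance from $z_g$ to $z'_g$ is 1 if the block is positive, and at least 3 otherwise.

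We then perform $\lceil5S\ln\nu\rceil$ \emph{trials}. A trial draws a challenge from the list and a permutation $\pi$, uniformly and independently. It feeds the $\pi$-translation to $\mathcal T$, without any time limit, and afterwards deletes the remaining edges of the translation. The trial \emph{tests} block $\pi(i)$, where $i$ is the number stored with the challenge. If the last answer is far, this block is \emph{cleared} for the round. The whole script given to $\mathcal T$ has size $O(SD^2+KS^2\log\nu)\le S_j$, and it does not depend on the answers.

After the trials of all batches, we evaluate the uncleared blocks directly, batch by batch, in time $O(D^2)$ each. We output 1 as soon as we find a positive block, and 0 if we find none.

\paragraph{Correctness.}
If a trial tests a positive block, the distance at its last query is at most 1. So the block is cleared only if $\mathcal T$ errs. With probability $1-O(\nu^{-2})$, no copy of $\mathcal T$ ever errs and every block is tested in every round. All outputs are then correct. The complementary event contributes negligibly to the expected time.

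\paragraph{Running time.}
Fix a batch and a period. Running $\mathcal T$ takes time $\tilde O(K\tau^{3j+1}S_j)=\tilde O(\tau K^2S^2)$. The first of these bounds also shows that only $\tilde O(\tau S_j/S)=\tilde O(\tau KS)$ trials take $t$ or more steps.

Consider a trial in a round in which the batch has no positive block. The state of $\mathcal T$ before the trial and the permutation $\pi$ form a random snapshot that is independent of the challenge. Its distribution is sound, because in this round the translation multiplies all distances by at least 3. By $(*)$, the trial ends with the answer near in fewer than $t$ steps with probability at most $2\tau$.

Every uncleared block was tested by a trial that ended with near. So the rounds without a positive block in the batch leave $\tilde O(\tau KS)$ uncleared blocks in expectation. Evaluating them takes time $\tilde O(\tau KSD^2)=\tilde O(\tau K^2S^2)$.

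There are $O(\nu^3/(K^2S^2))$ pairs of a batch and a period. In addition, each round evaluates at most one batch that has a positive block, in time $O(SD^2)=O(\nu)$. The expected total time is therefore $\tilde O(\tau\nu^3)=O(\nu^{3-\epsilon})$ for some $\epsilon>0$. Stopping the algorithm at ten times this bound contradicts the non-uniform OMv conjecture.

For the last statement of the theorem, take $L=\lfloor\log_2(1/\rho)\rfloor-1$.
\end{proof}

\end{document}
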